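\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}{Fact}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\pa}{\partial}

\begin{document}

\title[Singular Liouville equations with large mass]{On the solvability of singular Liouville equations for all large values of the mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The variational theory of the singular Liouville equation on a closed surface yields a solution when a certain space of weighted barycenters is not contractible. That space may be contractible on infinitely many intervals of the mass parameter $\rho$, and Carlotto showed that solutions can then fail to exist, in every genus. We prove that, for fixed data, this failure is confined to a bounded range of $\rho$. On any closed surface, for any metric, any positive datum $h$ and any non-integer weights $\alpha_j>-1$, the equation is solvable for \emph{all} sufficiently large $\rho$, singular values included, and the number of solutions tends to infinity. The result is uniform as long as $1+\alpha_j\ge\rho^{-\kappa}$, which gives a polynomial bound for Carlotto's non-existence threshold. The solutions consist of about $\rho/4\pi$ bubbles placed near an almost minimizer of a logarithmic energy.
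\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Consider a closed, connected, orientable surface $(\Sigma,g)$ of area one, a smooth positive function $h$, distinct points $p_1,\dots,p_m$ and non-zero weights $\alpha_j>-1$. This article concerns the equation
\begin{equation}\label{sing}
-\Delta_g u=\rho\left(\frac{he^{2u}}{\int_\Sigma he^{2u}\,dV_g}-1\right)-2\pi\sum_{j=1}^m\alpha_j(\delta_{p_j}-1),
\end{equation}
where $\rho>0$ is called the mass. We require $u-\alpha_j\log d(\cdot,p_j)$ to be bounded near $p_j$, and we count solutions up to additive constants. For the value of $\rho$ dictated by the Gauss--Bonnet formula, \eqref{sing} prescribes the curvature of a metric with cone angles $2\pi(1+\alpha_j)$, see \cite{tr}. With $\rho$ as a free parameter it is the mean field equation of point vortices \cite{clmp}, and it also arises in self-dual gauge theories \cite{ta}.

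Solutions can blow up only when $\rho$ approaches the set of \emph{singular values}
\[
\mathfrak S=\Big\{4\pi\Big(k+\sum_{j\in J}(1+\alpha_j)\Big):\ k\in\mathbb N,\ J\subseteq\{1,\dots,m\}\Big\},
\]
see \cite{brm,bt,bmo}. Outside $\mathfrak S$, existence in the supercritical range has been derived either from the topology of the very low sublevels of the energy \cite{dj,bdm,mr,bma,cm} or from the Leray--Schauder degree \cite{cl1,cl2}. A recent form of both methods is in \cite{ahwz}. For negative weights, the low sublevels are modelled on a space $\Sigma_{\rho,\underline\alpha}$ of weighted barycenters \cite{cm}. Carlotto \cite{ca} gave an algebraic criterion for its contractibility, and asked what can be said when it is contractible.

The case $m=1$, $\alpha\in(-1,0)$ already shows the difficulty. On each of the intervals
\begin{equation}\label{windows}
4\pi(k+1+\alpha)<\rho<4\pi(k+1),\qquad k=0,1,2,\dots,
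\end{equation}
the barycenter space is contractible and the degree is zero, so neither method applies. There is also a true obstruction. Tarantello \cite{ta} proved non-existence in the first interval on the round sphere, and conjectured existence there on tori. Carlotto \cite{ca} disproved this: for any $(\Sigma,g,h)$ and $\rho\notin4\pi\mathbb N$, there is $\alpha_*(\rho)>-1$ such that \eqref{sing} has no solution for $\alpha\le\alpha_*(\rho)$. A related theorem for spherical metrics is in \cite{mp}.

The intervals \eqref{windows} fill a positive proportion of the half-line, and it has remained open whether a given equation is solvable on them. Our main result is that, for large mass, there is no obstruction at all.

\begin{thm}\label{main}
Let $\Sigma,g,h,p_1,\dots,p_m$ be arbitrary, and let the weights $\alpha_j>-1$ be non-integer. For every $N$ there is $\rho_N$ such that \eqref{sing} has at least $N$ solutions for every $\rho\ge\rho_N$.

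Moreover, there is $\kappa>0$ such that $\rho_N$ can be chosen to work also when each negative weight $\alpha_j$ is replaced by any number in $[-1+\rho^{-\kappa},\alpha_j]$.
\end{thm}

The weights may have both signs, the genus is arbitrary, $\rho$ may belong to $\mathfrak S$, and no genericity is assumed. The case $m=0$ is included; for comparison, the Morse-theoretic multiplicity results of \cite{dem,bdm} need generic data. Taking $m=1$ we obtain the following.

\begin{cor}
For any $(\Sigma,g,h,p_1)$ and $\alpha\in(-1,0)$, equation \eqref{sing} is solvable throughout all but finitely many of the intervals \eqref{windows}. Any non-existence threshold as above satisfies $1+\alpha_*(\rho)<\rho^{-\kappa}$ for large $\rho$.
\end{cor}

By Carlotto's theorem, $\rho_1$ must tend to infinity as $\alpha\searrow-1$. Hence some restriction of the kind made in Theorem \ref{main} is necessary.

We deduce Theorem \ref{main} from a more precise statement. Let $P=\{p_1,\dots,p_m\}=P_+\cup P_-$, split according to the sign of the weight. For $p=p_j\in P_+$ put $\theta_p=1+\alpha_j$, and let $\Theta=\sum_{P_+}\theta_p$. Given $k$, let $I=\{1,\dots,k\}\cup P_+$, and put $\theta_i=1$ for $1\le i\le k$. Finally let $\theta_*=\max_I\theta_i$ and $\gamma=1/(100\theta_*)$.

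\begin{thm}\label{precise}
Under the assumptions of Theorem \ref{main}, and with the same uniformity in the negative weights, let $0<r_0<r_1$. If $k$ is large and $r\in[r_0,r_1]$, then \eqref{sing} has a solution for $\rho=4\pi(k+\Theta+r)$ with the following property. Put $\bar r=\rho^{-1/2-\gamma}$, and let $\nu$ be the multiple of $he^{2u}dV_g$ of mass $\rho/4\pi$. There are points $x_i$, $i\in I$, at mutual distances at least $10\bar r$, such that $\nu(B(x_i,\bar r))=\theta_i+o(1)$. Every ball of radius $\bar r$ disjoint from these balls has $\nu$-measure $o(1)$.
\end{thm}

The mechanism is as follows. A bubble always carries slightly more than its quantized mass. If $k$ bubbles share a fixed excess $r$, each of them receives about $r/k$ and is therefore very concentrated, although $\rho$ need not be close to $\mathfrak S$.

Two difficulties arise. First, the excess must really be shared, which requires the potential of $k$ almost optimally placed charges to be almost constant. We prove this in Sections 2 and 3. Second, the excess attracts itself and tends to collapse. In Section 5 we neutralize this instability by displacing the bubbles, after a reduction uniform in $k$ carried out in Section 4.

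Solutions with a \emph{fixed} number of bubbles were constructed in \cite{bp,cl1,egp,dkm,es,ef}. Those constructions need $\rho$ to be within an unspecified small distance of $\mathfrak S$. Solutions of large mass concentrating on a curve appear in \cite{kpv}. The idea of producing an unbounded number of peaks by maximizing a reduced energy comes from \cite{lnw,awz}, where the interaction has short range. From the theory of Coulomb gases we borrow Lieb's separation argument (see \cite{rs}), Elkies' lower bound (see \cite{la}), and the use of transport maps to expand the energy \cite{ls}. Potentials of Fekete points were studied in \cite{ss}. The entropy formulation goes back to \cite{clmp}, and our linking lemma is the usual one for generating functions \cite{vi}.

\begin{rem}
Positive integer weights are not covered, because the corresponding bubbles have extra degeneracies (see Lemma \ref{cell}). We make no claim about the optimal value of $\kappa$ or the growth rate of the number of solutions.
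\end{rem}

\medskip
\textsl{Notations}. Let $\G$ be the Green function with $-\Delta\G(\cdot,y)=8\pi(\delta_y-1)$ and zero mean. We write $\G\nu$ for the potential of a measure $\nu$. Put $\tilde h=h\exp(-\frac12\sum\alpha_j\G(\cdot,p_j))$. Through $2u=\G\nu-\frac12\sum\alpha_j\G(\cdot,p_j)$, equation \eqref{sing} is equivalent to
\begin{equation}\label{mod}
\nu=\tilde h\,e^{\G\nu+c}\,dV_g,\qquad \nu(\Sigma)=\rho/4\pi,\qquad c\in\R .
\end{equation}

We use conformal charts $z$ centred at $x\in\Sigma$, with values in $T_x\Sigma$ and differential the identity at $x$. They can be chosen to depend smoothly on $x$: take the rotationally symmetric charts of a conformal metric of constant curvature. In these charts $dV_g=J_x(z)dz$ and $\G=-4\log|z-z'|+H_x(z,z')$, with $H_x$ smooth. The Robin function is $R(x)=H_x(0,0)$. At the point with coordinate $z$ it equals $H_x(z,z)+2\log J_x(z)$, so
\begin{equation}\label{robin}
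\tfrac12\nabla R(x)=\nabla_1H_x(0,0)+\nabla\log J_x(0).
\end{equation}

Throughout,
\[
L=\log k,\qquad \ell=k^{-1/2},\qquad \sigma=\tau^2,
\]
where $\tau>0$ is a constant much smaller than $\gamma$. Constants $C$ do not depend on $k,\tau,r_0,r_1$. We always take $k$ large in terms of $\tau,r_0,r_1$, so powers of $L$ are absorbed in $k^{C\sigma}$. The negative weights may vary between $-1+k^{-\tau}$ and their given values, and all estimates are uniform in them. Thus $\kappa=\tau/2$ will do.

\section{The structure of almost minimizing configurations}

Define
\[
V=\log\tilde h+\tfrac12R+\sum_{p\in P_+}\theta_p\G(\cdot,p)=\log h+\tfrac12R+\sum_{p\in P}\beta_p\G(\cdot,p).
\]
Here $\beta_{p_j}=-\alpha_j/2$ on $P_-$ and $\beta_p=(1+\theta_p)/2$ on $P_+$. All the $\beta_p$ are positive, and this is our reason for placing a bubble at each point of $P_+$. For $y\in\Sigma^k$ let
\[
E(y)=\sum_{i<j}\G(y_i,y_j)+\sum_iV(y_i),\qquad e_k=\min E,\qquad X_\tau=\{E<e_k+\sigma L\}.
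\]
The set $X_\tau$ is open. A minimizer belongs to $X_\tau$ for every $\tau$.

We call \emph{charges} the points $y_j$, with strength $1$, and the points $p\in P$, with strength $\beta_p$. Let $d_*(z)$ be the distance from $z$ to the nearest charge, and $\beta(z)$ the strength of that charge. Put
\[
U^0=\sum_j\G(\cdot,y_j),\qquad U=U^0+V,\qquad U_i=\big(U-\G(\cdot,y_i)\big)(y_i).
\]

\begin{fct}\label{sep}
There are constants $C_0,\eta>0$ such that, with $s=k^{-1/2-C_0\sigma}$, the following hold for $y\in X_\tau$.
\begin{itemize}
\item[(a)] Distinct charges are at distance at least $10s$.
\item[(b)] There is a set $\mathcal G$ of $k-O(L)$ indices $i$ such that $y_i$ is at distance at least $\eta\ell$ from all other charges.
\item[(c)] $\sum_iU_i\ge-2kL-Ck$, $\ U_i\le CL$, and $U\ge-CL$.
\end{itemize}
\end{fct}

\begin{proof}
Suppose $y_i$ is at distance $d<\ell/2$ from another charge $z_0$ of strength $\beta$. The function $U-\G(\cdot,y_i)-\beta\G(\cdot,z_0)$ has Laplacian at most $Ck$. Hence its mean on the coordinate circle of radius $\ell$ about $y_i$ exceeds its value at $y_i$ by at most $C$. The mean of $\beta\G(\cdot,z_0)$ on that circle is $-4\beta\log\ell+O(1)$. So moving $y_i$ to a suitable point of the circle lowers $E$ by at least $4\beta\log(\ell/d)-C$. This gives (a).

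Choose $\eta$ so that the gain is at least $1$ when $d\le\eta\ell$. Take a maximal family of disjoint pairs $y_i,y_j$ at distance less than $\eta\ell$. Moving one point of each pair in turn shows that there are at most $\sigma L$ pairs. The unpaired points are $\eta\ell$-separated, so only $O(L)$ of them are within $\eta\ell$ of a paired point or of $P$. This gives (b).

The kernel $\G_t=e^{t\Delta}\G$ is positive semidefinite, $\G\ge\G_t-8\pi t$, and $\G_t(z,z)\le-2\log t+C$. Taking $t=1/k$ gives the first inequality in (c). Moving $y_i$ to $z$ shows that $U_i\le U(z)-\G(z,y_i)+\sigma L$. Integrating in $z$ gives the second inequality. Choosing $i$ with $U_i\ge-2L-C$ gives the third.
\end{proof}

We shall often use the following consequences of (a), valid for $z\in\Sigma$ and $t\ge\ell$:
\begin{equation}\label{sums}
\sum_{d(z,y_j)\le t}\frac1{s+d(z,y_j)}\le k^{1+C\sigma}t,\qquad \sum_j\frac1{(s+d(z,y_j))^{2}}\le k^{1+C\sigma}.
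\end{equation}

\begin{fct}\label{harn}
Let $y\in X_\tau$ and $A\ge\sigma L$. Suppose that $U\ge-A$ on $\{d_*\ge s\}$ and that $U_i\le-2L+A$ for all $i$. Then
\begin{equation}\label{flat}
U(z)=4\beta(z)\log^+\frac{\ell}{d_*(z)}+O(A)\qquad\text{on }\Sigma .
\end{equation}
In particular $U_i=-2L+O(A)$, and $U^0(p)=-2\beta_pL+O(A)$ for $p\in P$.
\end{fct}

\begin{proof}
On $B(y_i,4s)$ the function $f=U-\G(\cdot,y_i)$ differs by $O(1)$ from a harmonic function. It is at least $-2L-CA$ on the boundary, and $f(y_i)\le-2L+A$. By the minimum principle and Harnack's inequality, $f=-2L+O(A)$ on $B(y_i,2s)$.

Now spread each charge $p\in P$ uniformly over $B(p,C\ell)$, with $C$ so large that the resulting potential $\widetilde U$ is subharmonic away from the $y_i$. We have $|U-\widetilde U|\le 4\sum_p\beta_p\log^+(\ell/d(\cdot,p))+C$. The maximum principle outside the balls $B(y_i,s)$ therefore gives $U\le CA$ on $\{d_*\ge s\}$. Finally, apply the maximum principle to $U-\beta_p\G(\cdot,p)$ in $B(p,s)$.
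\end{proof}

\begin{fct}\label{quad}
Let $y\in X_\tau$, and write $F^*(z)=\sup_{B(z,\ell)}|F|$.
\begin{itemize}
\item[(a)] Every ball of radius $k^{-1/2+\sigma}$ contains some $y_j$.
\item[(b)] $|\nabla(U-\G(\cdot,y_i))|\le k^{1/2+C\sigma}$ on $B(y_i,4s)$, and $\sum_i|\nabla_{y_i}E|^2\le k^{1+C\sigma}$.
\item[(c)] For Lipschitz functions $f$,
\[
\Big|\sum_jf(y_j)-k\int f\Big|\le k^{1/2+C\sigma}\int(\nabla f)^*,\qquad \sum_j|f(y_j)|\le k^{1+C\sigma}\int f^*.
\]
\end{itemize}
\end{fct}

\begin{proof}
By Fact \ref{sep}(c), estimate \eqref{flat} holds with $A=CL$. Hence $\int_B|U^0|\le CLt^2$ on every ball $B$ of radius $t\ge\ell$. If $B$ contains no $y_j$, testing $\Delta U^0=8\pi k$ with a cut-off function gives $kt^2\le CL$. This proves (a).

The first part of (b) is an interior gradient estimate. By \eqref{sums}, the Hessian of $E$ has norm at most $\Lambda=k^{1+C\sigma}$ as long as each point moves by at most $s$. If $C$ is large, the step $-\Lambda^{-1}\nabla E$ is of this kind. It lowers $E$ by at least $|\nabla E|^2/2\Lambda$, and this amount cannot exceed $\sigma L$.

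For (c), interior $L^1$ estimates and the separation give $\int_{B(z,\ell)}|\nabla U^0|\le k^{C\sigma}\ell$. Now use $\sum f(y_j)-k\int f=\frac1{8\pi}\int\nabla U^0\cdot\nabla f$. The last inequality follows from the separation alone.
\end{proof}

\section{Proof that the potential is almost constant}

Fix a length $\lambda$ with $k^{-1/2+\tau}\le\lambda\le k^{-1/4}$. Let $\vartheta_z$ be the image, in the chart at $z$, of a fixed smooth radial probability measure scaled to radius $\lambda$. Put
\[
\psi_z=\G\vartheta_z,\qquad v_z=-\frac{\nabla\psi_z}{8\pi k},\qquad\text{so that}\qquad k\operatorname{div}v_z=\vartheta_z-1 .
\]
The field $v_z$ makes room for one extra charge at $z$. We have $\psi_z=\G(\cdot,z)+O(\lambda^2)$ outside $B(z,2\lambda)$. Both $\psi_z(z)$ and $\langle\vartheta_z,\psi_z\rangle$ equal $-4\log\lambda+O(1)$. Moreover
\[
|\nabla^lv_z|\le Ck^{-1}(\lambda+d(\cdot,z))^{-1-l},\qquad l=0,1,2.
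\]

Take points $z_a$ and numbers $t_a$ with $T=\sum|t_a|\le(\lambda/\ell)^{1/4}$. We abbreviate $v_{z_a}$ to $v_a$, and similarly for $\vartheta$ and $\psi$. Define
\begin{equation}\label{move}
x_i=\mathcal T_t(y_i),\qquad \mathcal T_t(z)=\exp_z\Big(\sum_at_av_a(z)\Big).
\end{equation}
Each point moves by at most $CT/(k\lambda)\le s/2$.

\begin{lem}\label{transport}
Let $y\in X_\tau$ and $\mathfrak e=k^{C\sigma}(\ell/\lambda)^{1/2}$. Then
\begin{align}
\pa_{t_a}\pa_{t_b}E(x)&=\langle\vartheta_a,\psi_b\rangle+O(\mathfrak e),\label{t1}\\
\pa_{t_b}\sum_j\G(z,x_j)&=-\psi_b(z)+O(\mathfrak e)\qquad\text{if }\min_jd(z,y_j)\ge s,\label{t2}\\
\pa_{t_b}U_i(x)&=-\psi_b(y_i)+O(\mathfrak e).\label{t3}
\end{align}
\end{lem}

\begin{proof}
For $z,z'\in\Sigma$ at distance $d$, put
\[
\mathcal A_a=k^{-1}(\lambda+d(z,z_a))^{-1}(\lambda+d(z',z_a))^{-1}.
\]
The vectors $v_a(z)$, $v_a(z')$ and, in a common chart, the difference quotient $(v_a(z)-v_a(z'))/d$ are $O(\mathcal A_a)$. Their gradients in $z,z'$ are $O(\mathcal A_a(\lambda^{-1}+d^{-1}))$. Since $\G$ is logarithmic, the kernel $\mathcal K_t=\pa_{t_a}\pa_{t_b}\G(\mathcal T_tz,\mathcal T_tz')$ satisfies
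\[
|\mathcal K_0|\le C\mathcal A_a\mathcal A_b,\qquad |\nabla\mathcal K_0|\le C\mathcal A_a\mathcal A_b(\lambda^{-1}+d^{-1}),\qquad |\mathcal K_t-\mathcal K_0|\le \frac{CT}{k\lambda^2}\mathcal A_a\mathcal A_b .
\]
Also $k^2\iint\mathcal A_a\mathcal A_b\le CL^2$. By Fact \ref{quad}(c), we may therefore replace $\mathcal K_t$ by $\mathcal K_0$ in the sum $\sum_{i\ne j}\mathcal K_t(y_i,y_j)$, with error $O(\mathfrak e)$.

Split $\mathcal K_0$ with a cut-off at distance $d_0=\sqrt{\ell\lambda}$ from the diagonal. The near part contributes at most $k^{C\sigma}d_0^2/\lambda^2$, both to the sum and to $k^2\iint\mathcal K_0$. For the far part, Fact \ref{quad}(c) in each variable shows that the sum and the integral differ by at most $k^{C\sigma}\ell/d_0$. Finally, $\frac12k^2\iint\mathcal K_0$ is a second derivative of the energy $\frac12\langle\cdot,\G\cdot\rangle$ of the measure $k(\mathcal T_t)_\#dV_g$. Since $\G1=0$, it equals
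\[
\langle k\operatorname{div}v_a,\G(k\operatorname{div}v_b)\rangle=\langle\vartheta_a,\psi_b\rangle .
\]
The terms $V(x_i)$ contribute at most $C(k\lambda)^{-2}\sum_id(y_i,P)^{-2}=O(\mathfrak e)$. This proves \eqref{t1}.

By \eqref{sums}, the left side of \eqref{t2} is $\sum_jf(y_j)+O(\mathfrak e)$, where $f=\nabla_2\G(z,\cdot)\cdot v_b$. Moreover $k\int f=-\psi_b(z)$. Cut off again at distance $d_0$ from $z$. The near parts of the sum and of the integral are at most $k^{C\sigma}d_0/\lambda$. The far part has $\int(\nabla f)^*\le CL/(k\lambda)$, so Fact \ref{quad}(c) gives \eqref{t2}.

The same argument, with the term $j=i$ omitted, gives \eqref{t3}. The motion of $x_i$ itself adds only $k^{1/2+C\sigma}/(k\lambda)$, by Fact \ref{quad}(b) and \eqref{sums}.
\end{proof}

Take a single point $z$, and let $B(z)$ be the derivative of $E(x)$ at $t=0$. By \eqref{t1} and the definition of $X_\tau$, we have $-\sigma L\le tB(z)+CLt^2$ for $|t|\le1$. The choice $t=\pm\tau$ gives
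\begin{equation}\label{B}
|B(z)|\le C\tau L .
\end{equation}

\begin{pro}\label{flatpro}
For $y\in X_\tau$, estimate \eqref{flat} holds with $A=C\tau L$.
\end{pro}

\begin{proof}
Take $\lambda=k^{-1/2+\tau}$. Then $\mathfrak e=o(1)$, and both $\psi_z(z)$ and $\langle\vartheta_z,\psi_z\rangle$ equal $2L+O(\tau L)$. For $t=\pm1$, \eqref{t1} and \eqref{B} give $E(x)=e_k+L+O(\tau L)$.

First take $z=y_i$ and $t=-1$. Then $U_i(x)=U_i+2L+O(\tau L)$ by \eqref{t3}. Deleting $x_i$ gives $e_{k-1}\le E(x)-U_i(x)$, that is,
\begin{equation}\label{remove}
U_i\le e_k-e_{k-1}-L+C\tau L .
\end{equation}
Next take $d_*(z)\ge s$ and $t=1$, and add a point at $z$. By \eqref{t2},
\begin{equation}\label{insert}
U(z)\ge e_{k+1}-e_k+L-C\tau L .
\end{equation}

Apply \eqref{insert} to a minimizer with $k-1$ points, at a point of $\{d_*\ge s\}$ where $U\le C$. Such a point exists because $\int U=O(1)$, $U\ge-CL$, and $\{d_*<s\}$ has area $o(1/L)$. We obtain $e_k-e_{k-1}\le-L+C\tau L$.

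Apply \eqref{remove} to a minimizer with $k+1$ points, at an index with $U_i\ge-2L-C$. We obtain $e_{k+1}-e_k\ge-L-C\tau L$.

Inserting these two bounds in \eqref{remove} and \eqref{insert} gives the hypotheses of Fact \ref{harn}, with $A=C\tau L$.
\end{proof}

\section{The reduction to finitely many variables}

Each bubble $i\in I$ has a centre $x_i$, a mass $\mu_i=\theta_i+t_i$ and a scale $\delta_i=\exp(q_i/2\theta_i)$. For $p\in P_+$ we always set $x_p=y_p=p$. We call $(x,\mu,q)$ \emph{admissible} if, for some $y\in X_\tau$,
\[
d(x_i,y_i)<k^{-3/4+2\gamma},\qquad |t_i|<3k^{\gamma-1/\theta_i},\qquad |q_i+(1+\theta_i)L|<C_1\tau L ,
\]
where $C_1$ is a large constant. Then
\[
\e_i:=(\delta_i/\ell)^2=k^{-1/\theta_i+O(\tau)},\qquad \sum_i\e_i\le k^{C\tau},\qquad |t_i|\le k^{2\gamma}\e_i .
\]

Let $z=z_i$ be the chart at $x_i$, and let $h_i$ be the value of $\tilde h/|z_i|^{2\theta_i-2}$ at $x_i$. Define
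\begin{align*}
E(x,\mu)&=\tfrac12\sum_{i\ne j}\mu_i\mu_j\G(x_i,x_j)+\sum_i\big(\mu_i\log h_i+\tfrac12\mu_i^2R(x_i)\big),\\
F_0(x,\mu,q)&=\sum_i\Big(\Lambda_i(\mu_i)+\frac{\mu_it_i}{\theta_i}q_i\Big)-E(x,\mu),
\end{align*}
where $\Lambda_i(\mu)=\mu\log(\mu\theta_i/\pi)-3\mu+\mu^2/\theta_i$. Note that $E(x,\theta)-E(x)$ is constant.

\begin{pro}\label{red}
There is a smooth function $\Phi=F_0+\Psi$ of admissible triples with the following properties.
\begin{itemize}
\item[(a)] Every critical point of $\Phi-c(\sum\mu_i-\rho/4\pi)$ in the variables $(x,\mu,q,c)$ gives a solution of \eqref{mod} that concentrates as in Theorem \ref{precise}.
\item[(b)] $|\pa_{q_i}\Psi|\le k^{C\tau}\e_i$, $\ |\pa_{\mu_i}\Psi|\le k^{-10\gamma}$, and $\sum_{i\le k}|\pa_{x_i}\Psi|\le k^{1/2+C\tau}$.
\item[(c)] $\Psi\le-\sum_{i\in\mathcal G}\e_i+o(1)$.
\item[(d)] If $y$ minimizes $E$, then $\Psi\ge-k^{\tau_0}\sum_{i\le k}\e_i-o(1)$ for every fixed $\tau_0>0$.
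\end{itemize}
\end{pro}

We begin with a single bubble. Let $\theta=1$, or let $\theta>1$ be non-integer. On $\R^2$ consider the probability measure
\[
d\omega=\frac{\theta|Y|^{2\theta-2}\,dY}{\pi(1+|Y|^{2\theta})^2},\qquad\text{for which}\qquad 2\theta\int\log|Y-Y'|\,d\omega(Y')=\log(1+|Y|^{2\theta}).
\]
Let $Z^*=(1-|Y|^{2\theta})/(1+|Y|^{2\theta})$. In the Fourier mode $j$, the solution of $-\Delta\varphi=8\pi\theta\varphi\,\omega$ that is regular at the origin has radial part $|Y|^j(j+\theta Z^*)$. This is bounded only if $j=0$ or $j=\theta$. Thus the bounded solutions are spanned by $Z^*$ and, when $\theta=1$, by the components of $Y/(1+|Y|^2)$.

Fix a smooth function $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Choose a radial $Z^0\in C_c^\infty(\{|Y|<1\})$ with $\int Z^0d\omega=0$ and $\int Z^0Z^*d\omega\neq0$. Put $Z=(Z^0,\zeta(2|Y|)Y)$ if $\theta=1$, and $Z=Z^0$ otherwise. The components of $Z$ pair non-degenerately in $L^2(\omega)$ with the bounded solutions above. Finally, with $\mathcal N(Y,Y')=\log(|Y-Y'|/(1+|Y|))$, put
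\[
Kf(Y)=-4\int\mathcal Nf\,d\omega(Y'),\qquad \|f\|_*=\sup_Y\int(1+|\mathcal N|)|f|\,d\omega(Y').
\]

\begin{lem}\label{cell}
If $\|\mathcal V-1\|_*+|\mu-\theta|$ is small, there is a unique small triple $(\varphi,c',b)$, with $\varphi\in L^\infty$, $c'\in\R$ and $b$ a constant vector, such that $f=\mathcal Ve^{\varphi+b\cdot Z}$ satisfies
\[
\varphi=c'+\mu K(f-1),\qquad\int f\,d\omega=1,\qquad\int fZ\,d\omega=0 .
\]
It depends smoothly on $(\mathcal V,\mu)$ and vanishes for $\mathcal V=1$.
\end{lem}

\begin{proof}
The operator $K$ is compact on $L^\infty$, so the linearization at $\mathcal V=1$, $\mu=\theta$ is Fredholm of index zero. An element of its kernel satisfies $-\Delta\varphi=8\pi\theta(\varphi+b\cdot Z)\omega$. Testing with the bounded solutions above gives $b=0$. The constraint $\int\varphi Z\,d\omega=0$ then gives $\varphi=0$, and so $c'=0$. The implicit function theorem applies.
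\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
\textsl{Step 1: the cells.} Let $d_i=d(\cdot,x_i)$ and $d_{ij}=d(x_i,x_j)$. Define a partition of unity by
\[
\chi_i=\hat\chi_i\Big/\sum_j\hat\chi_j,\qquad \hat\chi_i=\prod_{j\ne i}\zeta(d_i/d_j).
\]
The denominator is at least $1$. The function $\chi_i$ is supported in $\Omega_i=\{d_i\le2\min_jd_j\}$. By Fact \ref{quad}(a), this set has diameter at most $k^{-1/2+C\sigma}$. Also $\sum_j|\pa_{x_j}\chi_i|\le k^{C\tau}/\ell$.

Let $20s_i$ be the minimum of $\ell$ and the distance from $x_i$ to $P_-$ and to the other centres. Put $D_i=\{|z_i|\le s_i\}$. The disc $4D_i$ meets no other $\Omega_j$, so $\chi_i=1$ there. Let $\omega_i$ and $Z_i$ denote $\omega$ and $Z$, for $\theta=\theta_i$, in the variable $Y=z_i/\delta_i$.

We shall find measures $\nu_i$, with sum $\nu$, and constants $c_i,b_i$ such that
\begin{equation}\label{system}
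\nu_i=\chi_i\tilde h\,e^{\G\nu+c_i+b_i\cdot Z_i}\,dV_g,\qquad\nu_i(\Sigma)=\mu_i,\qquad\int Z_i\,d\nu_i=0 .
\end{equation}
On $\Omega_i$, with $H_i=H_{x_i}$ regarded as an integral kernel, put
\begin{align}
W_i&=\log\big(\tilde hJ_{x_i}/|z|^{2\theta_i-2}\big)+\mu_iH_i(z,0)+\sum_{j\neq i}\mu_j\G(\cdot,x_j),\notag\\
u_i&=\sum_{j\ne i}\G(\nu_j-\mu_j\delta_{x_j})+H_i(\nu_i-\mu_i\delta_{x_i}),\label{defu}\\
\mathcal V_i&=\chi_i\exp\big(W_i-W_i(0)+u_i-u_i(0)\big)\,(1+|Y|^{2\theta_i})^{-2t_i/\theta_i}.\notag
\end{align}
Write $\nu_i=\mu_if_i\omega_i$. Direct substitution shows that \eqref{system} is the system of Lemma \ref{cell} for $\mathcal V_i$, with
\begin{equation}\label{ci}
c_i=(2\mu_i/\theta_i-1)q_i-W_i(0)-u_i(0)+\log(\mu_i\theta_i/\pi)+c_i' .
\end{equation}
Moreover $W_i(0)=\pa_{\mu_i}E(x,\mu)$. For $i\le k$, \eqref{robin} gives
\begin{equation}\label{gradW}
\mu_i\nabla W_i(0)=\pa_{x_i}E(x,\mu)+O(|t_i|).
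\end{equation}

Let $\beta_i$ be the strength of the charge $y_i$. A term by term comparison using \eqref{sums} shows that $W_i-(U-\beta_i\G(\cdot,y_i))$ has oscillation $O(1)$ on $\Omega_i$. Put $\Pi=1+\sum_{p_j\in P_-}(\ell/d(\cdot,p_j))^{2|\alpha_j|}$. Proposition \ref{flatpro} and interior estimates give
\begin{equation}\label{W}
\begin{gathered}
e^{W_i-W_i(0)}\le k^{C\tau}\Pi\quad\text{on }\Omega_i,\\
|W_i-W_i(0)|\le C\tau L,\qquad \ell^l|\nabla^lW_i|\le k^{C\tau}\quad(l=1,2,3)\quad\text{on }3D_i .
\end{gathered}
\end{equation}
Outside $D_i$, the density of $\omega_i$ is at most $k^{C\tau}\e_i/\ell^2$. The singularities of $\Pi$, multiplied by a logarithm, cost a factor $(1+\alpha_j)^{-2}\le k^{2\tau}$ upon integration. Hence
\begin{equation}\label{tail}
\|\Pi\mathbf 1_{\Omega_i\setminus D_i}\|_*+\|1-\mathbf 1_{D_i}\|_*\le k^{C\tau}\e_i .
\end{equation}

\medskip
\textsl{Step 2: solution of \eqref{system}.} Put $\varrho_i=\min(1,|z_i|/\ell)$. Call a signed measure $\xi$ on $\Omega_i$ \emph{small} if it has total mass zero and $|\xi|\le(\sqrt{\e_i}+\varrho_i)\Pi\omega_i$. For such a measure, \eqref{tail} and direct integration give
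\begin{equation}\label{moment}
\int\varrho_i\,d|\xi|\le k^{C\tau}\e_i .
\end{equation}
Write $\G\xi=\int(\G(\cdot,z')-\G(\cdot,x_i))\,d\xi(z')$. For $j\neq i$ and $l=1,2,3$ we obtain
\begin{equation}\label{far}
\sup_{\Omega_j}|\G\xi|\le\frac{k^{C\tau}\e_i\ell}{\ell+d_{ij}},\qquad \sup_{3D_j}\ell^l|\nabla^l\G\xi|\le\frac{k^{C\tau}\e_i\ell^2}{(\ell+d_{ij})^2}.
\end{equation}
Indeed, for distant cells this follows from \eqref{moment}. For neighbouring cells, use \eqref{moment} on $D_i$, \eqref{tail} on $\Omega_i\setminus D_i$, and the fact that $\G\xi$ is harmonic in $4D_j$. Similarly, $H_i\xi=O(k^{C\tau}\e_i\ell)$ in $C^3$.

We compare $\nu_i$ with the truncated bubble
\[
\nu_i^0=\mu_if_i^0\omega_i,\qquad f_i^0=\mathbf 1_{D_i}/\omega_i(D_i).
\]
By radial symmetry and the mean value property, $\G(\nu_i^0-\mu_i\delta_{x_i})$ is a constant $M_i$ outside $D_i$, and $M_i=(2\pi+o(1))\int|z|^2d\nu_i^0$. Thus $kM_i$ is comparable to $L\e_i$ if $i\le k$, and to $\e_i$ if $i\in P_+$. Also $H_i(\nu_i^0-\mu_i\delta_{x_i})=O(M_i)$ in $C^3$.

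Give families $u=(u_i)$ the norm $\|u\|=\max_i(\sup_{\Omega_i}|u_i|+\ell\sup_{D_i}|\nabla u_i|)$. If $\|u\|\le1$, then \eqref{W} and \eqref{tail} give $\|\mathcal V_i-1\|_*\le k^{C\tau}\sqrt{\e_i}$. So Lemma \ref{cell} defines $\nu_i$, and
\[
\xi_i=\nu_i-\nu_i^0\quad\text{is $k^{C\tau}$ times a small measure.}
\]
For two families $u,u'$ we have $|\mathcal V_i-\mathcal V_i'|\le k^{C\tau}\|u-u'\|\varrho_i\Pi$ on $\Omega_i$. Hence $\nu_i-\nu_i'$ is $k^{C\tau}\|u-u'\|$ times a small measure.

Now sum \eqref{far} over the cells, using \eqref{sums}. The family given by the right side of \eqref{defu} has norm at most
\[
k^{C\tau}(\ell+k^{-1/\theta_*})\le k^{-20\gamma},
\]
and its Lipschitz constant in $u$ obeys the same bound. The contraction principle solves \eqref{system}. At the fixed point, \eqref{far} also gives
\begin{equation}\label{u}
\|u\|\le k^{-20\gamma},\qquad\sum_i\sup_{3D_i}\ell^l|\nabla^lu_i|\le k^{C\tau}\quad(l=1,2,3).
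\end{equation}

The solution depends smoothly on the parameters. To see this, regard \eqref{system} as a smooth system for $w=\G\nu\in C^0(\Sigma)$ and the constants $c_i,b_i$. Its linearization is Fredholm of index zero. An element of the kernel gives a fixed vector of the derivative of our contraction, so it vanishes, by the invertibility in Lemma \ref{cell}. The implicit function theorem and uniqueness give the claim.

\medskip
\textsl{Step 3: proof of (a) and (b).} Define $\Phi=F((\nu_i))$, where
\[
F((\nu_i))=\sum_i\int\Big(\log\frac{d\nu_i}{\chi_i\tilde h\,dV_g}-1\Big)d\nu_i-\frac12\langle\nu,\G\nu\rangle .
\]
Our solution is a critical point, with critical value $\Phi$, of the functional
\[
(w,c_i,b_i)\mapsto\frac1{16\pi}\int|\nabla w|^2-\sum_i\int\chi_i\tilde he^{w+c_i+b_i\cdot Z_i}+\sum_ic_i\mu_i,\qquad\int w=0 .
\]
The derivatives of $\Phi$ are therefore those of this expression with respect to the parameters:
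\begin{gather*}
\pa_{\mu_i}\Phi=c_i,\qquad\pa_{q_i}\Phi=\frac1{2\theta_i}\int z\cdot\nabla(b_i\cdot Z_i)\,d\nu_i,\\
\pa_{x_i}\Phi=\int\nabla(b_i\cdot Z_i)\,d\nu_i+O(|b_i|)-\sum_j\int(\pa_{x_i}\chi_j)\,\tilde he^{w+c_j}dV_g .
\end{gather*}

At a critical point as in (a), every $c_i$ equals $c$. The last sum then vanishes, because $\sum\chi_j=1$. We are left with
\[
\int Y\cdot\nabla_Y(b_i\cdot Z)f_i\,d\omega=0\qquad\text{and, if $i\le k$,}\qquad\int\nabla_Y(b_i\cdot Z)f_i\,d\omega=O(\delta_i|b_i|).
\]
Here $f_i=1+o(1)$ on the support of $Z$. For $f_i=1$, integration by parts turns the two left sides into non-zero multiples of the pairings of $b_i\cdot Z$ with $Z^*$ and with $Y/(1+|Y|^2)$. Hence $b_i=0$, and summing \eqref{system} gives \eqref{mod}.

We have $\delta_i\ll\bar r\ll s$ and $\nu_i(\Sigma\setminus B(x_i,\bar r))\le k^{2\gamma+C\tau}\e_i$. A ball of radius $\bar r$ meets at most $k^{C\tau}$ cells. The concentration statement follows, and (a) is proved.

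The bound on $\pa_{\mu_i}\Psi$ follows from \eqref{ci}, \eqref{u} and $|c_i'|\le k^{C\tau}\sqrt{\e_i}$. The other two bounds come from Pohozaev identities. On $3D_i$, the density $N$ of $\nu_i$ with respect to $dz$ satisfies
\[
\log N=(2\theta_i-2)\log|z|+N_0+W_i+u_i+c_i+b_i\cdot Z_i,\qquad N_0=-4\log|\cdot|*\nu_i .
\]
Let $\zeta_i=\zeta(|z|/s_i)$, and recall that $\nu_i(\Sigma\setminus D_i)\le k^{C\tau}\e_i$. Symmetrizing the double integrals gives
\[
\int\zeta_i\,z\cdot\nabla N_0\,d\nu_i=-2\mu_i^2+O(k^{C\tau}\e_i),\qquad\int\zeta_i\nabla N_0\,d\nu_i=O(k^{C\tau}\e_i/\ell).
\]
Suppose $\ell^l|\nabla^l\phi|\le k^{C\tau}$ on $2D_i$ for $l=0,1,2$. Then the symmetry of $\nu_i^0$ and \eqref{moment} give
\[
\int\zeta_i\phi\,d\nu_i=\mu_i\phi(0)+O(k^{C\tau}\e_i).
\]
Apply this to $\phi=z\cdot\nabla(W_i+u_i)$ and to $\phi=\ell\nabla(W_i+u_i)$. The identities $\int\operatorname{div}(\zeta_iNz)\,dz=0$ and, for $i\le k$, $\int\nabla(\zeta_iN)\,dz=0$ become
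\begin{align*}
\int z\cdot\nabla(b_i\cdot Z_i)\,d\nu_i&=2\mu_it_i+O(k^{C\tau}\e_i),\\
\int\nabla(b_i\cdot Z_i)\,d\nu_i&=-\mu_i\nabla(W_i+u_i)(0)+O(k^{C\tau}\e_i/\ell).
\end{align*}
The first gives the bound on $\pa_{q_i}\Psi$. Combine the second with \eqref{gradW}, \eqref{u} and $|b_i|\le k^{C\tau}\sqrt{\e_i}$. The terms containing $\pa\chi_j$ are supported in $\Omega_j\setminus D_j$, and they total at most $k^{C\tau}\sum\e_j/\ell$. This completes the proof of (b).

\medskip
\textsl{Step 4: proof of (c) and (d).} The measures $\nu_i^0$ satisfy the constraints in \eqref{system}. With $\xi=\sum\xi_i$, this gives the exact identity
\begin{equation}\label{KL}
\Phi=F((\nu_i^0))-\sum_i\mathcal D_i+\tfrac12\langle\xi,\G\xi\rangle,\qquad\mathcal D_i=\int\log\frac{d\nu_i^0}{d\nu_i}\,d\nu_i^0\ge0 .
\end{equation}

We claim that $\langle\xi,\G\xi\rangle=o(1)$. By \eqref{moment} and \eqref{far}, the terms with $i\ne j$ total at most $k^{-20\gamma+C\tau}\sum\e_i$. For the diagonal terms, put $g_i=\ell|\nabla W_i(0)|+\ell\sup_{D_i}|\nabla u_i|$. Taylor expansion of $W_i$ gives
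\[
\|\mathcal V_i-1\|_*\le k^{C\tau}(g_i\sqrt{\e_i}+k^{2\gamma}\e_i).
\]
By Lemma \ref{cell} and \eqref{tail}, the same bound holds for $\|f_i-f_i^0\|_*$. Moreover $|\langle\xi_i,\G\xi_i\rangle|\le C\|f_i-f_i^0\|_*^2$. Now
\[
\sum_{i\le k}g_i^2\le k^{3/4}.
\]
This follows from Fact \ref{quad}(b), \eqref{gradW} and \eqref{u}. Indeed, replacing $y$ by $x$ changes each force by at most $k^{1/4+2\gamma+C\sigma}$, and the change of masses adds at most $k^{3\gamma}$ to the sum. Hence the diagonal terms with $i\le k$ total $o(1)$. So do the finitely many others, and the claim is proved.

Next we compute $F((\nu_i^0))$. In the flat chart, the entropy and logarithmic self-interaction of the full bubble $\mu_i\omega_i$ add up to $\Lambda_i(\mu_i)+\mu_it_iq_i/\theta_i-\mu_i\log h_i$. Truncation changes this by
\[
\mu_i\int f_i^0\log f_i^0\,d\omega+\frac{2\mu_it_i}{\theta_i}\int(f_i^0-1)\log(1+|Y|^{2\theta_i})\,d\omega-\frac{\mu_i^2}2\int(f_i^0-1)K(f_i^0-1)\,d\omega ,
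\]
which is $O(\delta_i^2/s_i^2)$. The functions $H_i$ and $\log(\tilde hJ_{x_i}/|z|^{2\theta_i-2})$ have bounded Laplacian on $D_i$. By radial symmetry they may be frozen at the centre, with error $O(M_i)$. For $i\ne j$,
\[
\langle\nu_i^0,\G\nu_j^0\rangle=\mu_i\mu_j\G(x_i,x_j)+\mu_jM_i+\mu_iM_j .
\]
Altogether,
\begin{equation}\label{test}
F((\nu_i^0))=F_0-(1+o(1))\sum_ikM_i+O\Big(\sum_i\delta_i^2/s_i^2\Big).
\end{equation}
For $i\in\mathcal G$ we have $\delta_i^2/s_i^2\le C\e_i$, while $kM_i\ge L\e_i/C$. The remaining $O(L)$ indices contribute $o(1)$. Together with \eqref{KL}, this proves (c).

If $y$ is a minimizer, then \eqref{W} and the bounds on $s_i$ and $\Omega_i$ hold with any fixed $\tau'>0$ in place of $\tau$. Hence $\|\mathcal V_i-1\|_*\le k^{C\tau'}\sqrt{\e_i}$. On $D_i$, the function $\phi=\log(f_i/f_i^0)$ therefore satisfies $|\phi|\le k^{C\tau'}(\sqrt{\e_i}+\varrho_i)$ and $e^\phi\le k^{C\tau'}$. Consequently
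\[
\mathcal D_i=\int(e^\phi-1-\phi)\,d\nu_i^0+\nu_i(\Sigma\setminus D_i)\le k^{C\tau'}\e_i ,
\]
provided that $\Omega_i$ is at distance at least $\ell$ from $P_-$. There are at most $k^{C\tau}$ other cells, and each has $\mathcal D_i\le k^{C\tau}\e_i$. Those cells, and the cells with $i\in P_+$, contribute $o(1)$. Now (d) follows from \eqref{KL} and \eqref{test}, upon choosing $\tau'$ small.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{precise}}

We first record the linking argument. For a function $S(\mathfrak b,\xi)$, a \emph{fibre value} at $\mathfrak b$ is a critical value of $S(\mathfrak b,\cdot)$.

\begin{lem}\label{link}
Let $\mathcal B$ be an open subset of a closed connected manifold $\mathcal M$, and let $Q$ be a non-degenerate quadratic form on $\R^n$. Let $S=Q+J$ on $\mathcal B\times\R^n$, where $J$ is smooth and $J,dJ$ are bounded over compact subsets of $\mathcal B$. Suppose there are a compact set $\mathcal B_0\subset\mathcal B$, a point $\mathfrak b_0\in\mathcal B_0$ and a number $A$ such that all fibre values at $\mathfrak b_0$ exceed $A$, while all fibre values outside $\mathcal B_0$ are less than $A$. Then $S$ has a critical point.
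\end{lem}

\begin{proof}
Take smooth functions $\eta_1,\eta_2:\mathcal M\to[0,1]$ as follows. The function $\eta_1$ vanishes near $\mathcal B_0$. The function $\eta_2$ has compact support in $\mathcal B$ and equals $1$ wherever $\eta_1<1$. For a large constant $A'$, the function $Q+\eta_2J-A'\eta_1$ satisfies the hypotheses on all of $\mathcal M\times\R^n$, and it agrees with $S$ near $\mathcal B_0\times\R^n$. Call it $S$ again. It suffices to find a critical value at least $A$.

Suppose there is none. Let $\R^\pm$ be the positive and negative spaces of $Q$. The gradient of $S$ is bounded away from zero on $\{S\ge A\}$, and $S$ is bounded above on $\mathcal M\times\R^-$. So the normalized gradient flow deforms this set, in bounded time, into $\{S<A\}$. Let $\phi_-$ be the final map. Likewise, the flow in the fibre over $\mathfrak b_0$ deforms $\R^+$ into $\{S(\mathfrak b_0,\cdot)>A\}$, with final map $\phi_+$.

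Both deformations move points by a bounded amount. Hence the map
\[
(\mathfrak b,\xi_-,\xi_+)\mapsto\phi_-(\mathfrak b,\xi_-)-\phi_+(\xi_+),
\]
with subtraction in the fibre, is properly homotopic to a diffeomorphism of $\mathcal M\times\R^n$. It has degree one modulo two, so it takes the value $(\mathfrak b_0,0)$. This gives a point where both $S<A$ and $S>A$, a contradiction.
\end{proof}

We now choose coordinates in which a change of the masses is accompanied by a displacement that neutralizes it. Let $\lambda=k^{-1/4}$ and $\bar t_i=k^{\gamma-1/\theta_i}$. For $y\in X_\tau$ and $|t_i|\le2\bar t_i$, define $x=x(y,t)$ by \eqref{move}, with the points $z_a=y_a$, $a\in I$. Then $T\le Ck^\gamma$ and $|\pa_{t_i}x_j|\le Ck^{-3/4}$. Put
\[
\mathcal E(y,t)=E(x(y,t),\theta+t),\qquad\widehat U_i(y)=\pa_{t_i}\mathcal E(y,0).
\]

\begin{lem}\label{neutral}
In this range,
\[
\widehat U_i=-(1+\theta_i)L+O(\tau L),\qquad\pa_{t_i}\mathcal E(y,t)=\widehat U_i+O(k^{-10\gamma}).
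\]
Moreover, the mean of $\widehat U_i$ over $i\in\mathcal G$ is at least $-2L-C\sqrt L$.
\end{lem}

\begin{proof}
Let $E_i=\pa_{\mu_i}E(\cdot,\theta)$. It equals $U_i+R(y_i)/2$ for $i\le k$, and $U^0(p)$ plus a constant for $i=p\in P_+$. Since $\widehat U_i=E_i(y)+B(y_i)$, the first claim follows from Proposition \ref{flatpro} and \eqref{B}.

Write $\G_{ij}=\G(x_i,x_j)$ for $i\ne j$, and $\G_{ii}=R(x_i)$. Then
\[
\mathcal E=E(x,\theta)+\sum_jt_jE_j(x)+\tfrac12\sum_{j,l}t_jt_l\G_{jl}.
\]
Lemma \ref{transport} applies with $\mathfrak e=k^{-1/8+C\sigma}$. Also $|\pa_{t_i}\G_{jl}|\le k^{-1/4+C\sigma}$. Hence
\[
\pa_{t_i}\mathcal E-\widehat U_i=\sum_jt_j\big[\langle\vartheta_i,\psi_j\rangle-\psi_i(y_j)-\psi_j(y_i)+\G_{ij}\big]+O(k^{\gamma-1/8+C\sigma}).
\]
If $d(y_i,y_j)\ge4\lambda$, the four terms in the bracket cancel up to $O(k^{\gamma-1/2})$. For the other $j$ the bracket is $O(L)$, and the corresponding $|t_j|$ total at most $k^{\gamma+C\sigma}(\lambda^2+k^{-1/\theta_*})$. This proves the second claim.

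By Fact \ref{sep}, the mean of $U_i$ over $\mathcal G$ is at least $-2L-C$. Let $\bar B$ and $\bar\vartheta$ be the means of $B(y_i)$ and $\vartheta_i$ over $\mathcal G$. The density of $\bar\vartheta$ is bounded, because these points are $\eta\ell$-separated. Apply \eqref{t1} with $t_j=t/|\mathcal G|$ for $j\in\mathcal G$, where $|t|\le\sqrt L$. We obtain $-\sigma L\le t\bar B+Ct^2$, and so $|\bar B|\le C\sqrt L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $\mathcal B=X_\tau\times(-\tau L,\tau L)$, regarded as an open subset of $\Sigma^k\times S^1$. Let $\bar q=k^{-2\gamma}$. For $(y,c)\in\mathcal B$, and $(t,q')$ in the box $|t_i|\le2\bar t_i$, $|q_i'|\le2\bar q$, put
\begin{gather*}
q_i=c+\widehat U_i(y)-\Lambda_i'(\theta_i)+q_i',\\
S(y,c,t,q')=\Phi\big(x(y,t),\theta+t,q\big)-c\Big(\sum_it_i-r\Big).
\end{gather*}
These triples are admissible if $C_1$ is large. For fixed $t$, the differential of $y\mapsto x(y,t)$ differs from the identity by $O(T/(k\lambda^2))=o(1)$ in the maximum norm. So $(y,c,t,q')\mapsto(x,\mu,q,c)$ is a local diffeomorphism. By Proposition \ref{red}(a), it suffices to find a critical point of $S$ inside the box.

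Proposition \ref{red}(b) and Lemma \ref{neutral} give
\[
\pa_{q_i'}S=t_i+O(t_i^2+k^{C\tau}\e_i),\qquad\pa_{t_i}S=q_i'+O(k^{-10\gamma}).
\]
In the second formula, the dependence of $\Psi$ on $x$ contributes at most $k^{1/2+C\tau}\cdot Ck^{-3/4}$. Since $\tau\ll\gamma$, the function $J=S-\sum t_iq_i'$ satisfies
\[
|\pa_{q_i'}J|\le\bar t_i/2,\qquad|\pa_{t_i}J|\le\bar q/2\qquad\text{on the box.}
\]
Take a smooth $1$-Lipschitz map $\R\to(-2,2)$ that is the identity on $[-1,1]$. Compose $J$ with the rescaled copies of this map, one in each variable $t_i$ and $q_i'$. This extends $J$ from the half-size box to all $(t,q')$, and the two bounds are preserved. Every fibre critical point of $\sum t_iq_i'+J$ then satisfies $|t_i|\le\bar t_i/2$ and $|q_i'|\le\bar q/2$, where nothing has been changed. We apply Lemma \ref{link} to this extension.

On the box, the quantities $\sum|t_iq_i'|$, $L\sum t_i^2$ and $Tk^{-10\gamma}$ are all $o(1)$. By Lemma \ref{neutral}, there is a constant $S_0$, independent of $(y,c,t,q')$, such that
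\begin{equation}\label{value}
S-S_0=-(E(y)-e_k)+rc+\Psi+o(1).
\end{equation}
For $i\le k$ we have $\e_i=ke^{q_i}$. So Proposition \ref{red}(c), Jensen's inequality and Lemma \ref{neutral} give
\[
\Psi\le-\exp(c-C\sqrt L)+o(1).
\]

Let $\mathcal B_0=\{E\le e_k+\sigma L/2\}\times[-\tau L/2,\tau L/2]$. Outside $\mathcal B_0$, one of three cases occurs.
\begin{itemize}
\item If $E>e_k+\sigma L/2$, maximizing in $c$ gives $S-S_0\le-\sigma L/2+o(L)$.
\item If $c<-\tau L/2$, then $S-S_0\le-r_0\tau L/2+o(1)$.
\item If $c>\tau L/2$, then $S-S_0\le r_1\tau L-k^{\tau/4}$.
\end{itemize}
In every case $S-S_0<-c_*L$, where $c_*=\min(\sigma,r_0\tau)/4$.

Now let $y$ be a minimizer of $E$, and fix a small $\tau_0>0$. Then $B=0$, and Proposition \ref{flatpro} holds with arbitrarily small $\tau$. Hence $\sum_{i\le k}\e_i\le k^{\tau_0}e^c$. Choose $c=-2\tau_0L$. Proposition \ref{red}(d) gives $\Psi\ge-1-o(1)$, and by \eqref{value}
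\[
S-S_0\ge-2r_1\tau_0L-2>-c_*L
\]
if $\tau_0$ is small enough. The point $\mathfrak b_0=(y,c)$ lies in $\mathcal B_0$. Lemma \ref{link}, with $A=S_0-c_*L$, provides the required critical point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For large $\rho$, write $\rho/4\pi=k+\Theta+r$ with $r\in[1,2)$. Apply Theorem \ref{precise} to the pairs $(k-j,r+j)$ for $j=0,\dots,N-1$, with $r_0=1$ and $r_1=N+1$. This gives $N$ solutions for the same $\rho$.

For the $j$-th solution, the set $\{z:\nu(B(z,\bar r))\ge1/2\}$ contains the centres $x_i$ and is contained in $\bigcup_iB(x_i,2\bar r)$. Its largest $5\bar r$-separated subset therefore has exactly $k-j+|P_+|$ elements. Hence the $N$ solutions are distinct.
\end{proof}

\end{document}
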